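\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand\Pcal{\mathscr{P}}
\newcommand\Dcal{\mathscr{D}}
\newcommand\Zcal{\mathscr{Z}}
\newcommand\Pbb{\mathbb{P}}
\newcommand\Tbb{\mathbb{T}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\Coll}{\operatorname{Coll}}
\newcommand\MA{\mathrm{MA}}
\newcommand\FA{\mathrm{FA}}
\newcommand\PFA{\mathrm{PFA}}
\newcommand\MRP{\mathrm{MRP}}
\newcommand\SCH{\mathrm{SCH}}
\newcommand\rest{\mathbin{\upharpoonright}}
\newcommand\seq[1]{\langle #1\rangle}

\subjclass[2020]{03E05, 03E35, 03E47, 03E50, 03E57}

\title[Forcing axioms and a large continuum]
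{Forcing axioms which decide a large continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\kappa\geq\omega_2$ be any regular cardinal.
We introduce a forcing axiom for $\kappa$ dense sets which extends
$\MA_\kappa$ and prove it consistent relative to a supercompact cardinal.
The axiom implies that $2^\omega=2^\kappa=\kappa^+$, that
$L(\Pcal(\kappa))$ satisfies the Axiom of Choice, that $\square(\lambda)$
fails for all regular $\lambda>\kappa$, and that the Singular Cardinals
Hypothesis holds.
The proofs go through a form of Moore's Mapping Reflection Principle for
chains of length $\kappa$.
\end{abstract}

\maketitle

\section{Introduction}

Martin's Axiom puts no upper bound on the continuum, but its best known
strengthenings do, and they agree on the value.
Foreman, Magidor, and Shelah \cite{FMS} derived $2^\omega=\omega_2$ from
Martin's Maximum, and Todor\v{c}evi\'c and Veli\v{c}kovi\'c derived it from
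$\PFA$ (see \cite{Vel}).
Moore \cite{Moore} then isolated the Mapping Reflection Principle ($\MRP$), a
consequence of $\PFA$ which codes subsets of $\omega_1$ by ordinals below
$\omega_2$ and refutes $\square(\lambda)$.
Viale \cite{Viale} showed that it also implies the Singular Cardinals
Hypothesis ($\SCH$).

It is natural to ask whether $\omega_2$ is the only value which can be
singled out in this way.
There are real obstacles to raising the number of dense sets.
The literal analog of Martin's Maximum is false at each regular
$\kappa\geq\omega_2$ \cite{Sh784}, and club guessing refutes the literal
analog of $\MRP$.
Neeman \cite{Neeman} has announced an analog of $\PFA$ for $\omega_2$ dense
sets, based on side conditions of two sizes.\footnote{As I recall it, Neeman
has also announced in lectures that a version of his axiom gives an analog of
$\MRP$ and a well ordering of the reals of type $\omega_3$. I know of no
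published account, but I claim no priority for that value.}
The direct generalization of these side conditions to three sizes breaks
down \cite{AK}.
These difficulties are surveyed in \cite{Dz}, and values of the continuum
obtained from generic large cardinals are discussed in \cite{FO}.

The aim of this note is to show that forcing axioms can decide the
continuum to be $\kappa^+$ for any regular $\kappa\geq\omega_2$.
The main axiom has a parameter, a $\diamondsuit$-like partial function
$h$ from $\kappa$ to $\kappa$ which I will call an \emph{oracle}.
It tries to predict the ordertype of $N\cap\kappa^+$ from $N\cap\kappa$,
for elementary submodels $N$ of size less than $\kappa$.
Roughly, a forcing is \emph{$h$-closed} if it is ${<}\kappa$-closed except
where the prediction succeeds.
The precise definitions are in Section \ref{def:sec}.
\begin{description}
\item[$\FA(h)$]
The function $h$ is an oracle on $\kappa$.
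Moreover, if $P$ is $h$-closed and forces that $h$ is still an oracle,
$\dot Q$ is a $P$-name for a c.c.c.\ forcing, and $\Dcal$ consists of
$\kappa$ dense subsets of $P*\dot Q$, then some filter meets all members of
$\Dcal$.
\end{description}
This class includes, up to equivalence, all ${<}\kappa$-closed$\,*\,$c.c.c.\
forcings.
The reason that it can be iterated is simple.
If each stage of an iteration is $h$-closed with respect to its own version of
$\kappa^+$, then for any given $N$ the prediction succeeds at no more than one
stage.
The guessing property of $h$ then ensures that what was done at that stage
remains visible on a stationary set.

We will prove the following results, in which $\kappa\geq\omega_2$ is regular
and $\MRP(h)$ is a version of $\MRP$ for chains of length $\kappa$.

\begin{thm}\label{con:thm}
If there is a supercompact cardinal above $\kappa$, then $\FA(h)$ holds for
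some oracle $h$ on $\kappa$ in a forcing extension which preserves all
cofinalities up to and including $\kappa$.
\end{thm}

\begin{thm}\label{mrp:thm}
$\FA(h)$ implies $\MA_\kappa$ and $\MRP(h)$.
\end{thm}

\begin{thm}\label{c:thm}
$\MRP(h)$ implies that $2^\kappa=\kappa^+$ and that $\Pcal(\kappa)$ has a well
ordering definable with parameters over $H(\kappa^+)$.
Hence $\FA(h)$ implies that $2^\omega=\kappa^+$ and that $L(\Pcal(\kappa))$
satisfies the Axiom of Choice.
The bounded form of $\FA(h)$ suffices for this.
\end{thm}

\begin{thm}\label{sq:thm}
$\MRP(h)$ implies that $\square(\lambda)$ fails for all regular
$\lambda>\kappa$, and that $\mu^\omega=\mu^+$ for all cardinals $\mu>\kappa$
of countable cofinality.
Hence $\FA(h)$ implies $\SCH$.
\end{thm}

If only the value of the continuum is wanted, the oracle can be traded for the
usual ``plus'' clause, which asks the filter to interpret a given name for a
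stationary subset of $\kappa$ as a stationary set.

\begin{thm}\label{plus:thm}
The plus version of the forcing axiom for ${<}\kappa$-closed$\,*\,$c.c.c.\
forcings and $\kappa$ dense sets implies $2^\omega=\kappa^+$.
It can be forced, preserving cofinalities up to and including $\kappa$, from a
supercompact cardinal above $\kappa$.
\end{thm}

These theorems lift the effect of $\PFA$ on cardinal arithmetic and on square.
They fall short of a full higher $\PFA$: I do not obtain the tree
property at $\kappa^+$ or analogs of its Ramsey theoretic consequences.

Several ingredients are borrowed.
Sections \ref{mrp:sec}, \ref{c:sec}, and \ref{sq:sec} adapt the arguments of
\cite{Moore} and \cite{Viale}.
Mixed supports go back to Mitchell \cite{Mitchell}; see \cite{AS} for
iterations of c.c.c.\ and closed forcings and \cite{GK} for distributive
iterands.
Shelah has studied forcing axioms for forcings which are complete on a
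prescribed family of models \cite{Sh587}, and iterations in which the
exceptional stationary set varies with the stage \cite{ShMany}.
A recent forcing axiom with a $\diamondsuit$-like parameter appears in
\cite{Sakai}.
The new point here is to let an ordertype determine the exceptional set.

The notation is as follows.
A regular cardinal $\kappa\geq\omega_2$ is fixed throughout, and \emph{small}
means of size less than $\kappa$.
A \emph{model} is a small $N\prec H(\theta)$, for a regular
$\theta>\kappa^+$, such that $\kappa\in N$ and $\kappa_N=N\cap\kappa$ is an
ordinal.
Small elements of a model are subsets of it.
A \emph{chain} is a continuous $\in$-increasing sequence of models in a single
$H(\theta)$, and a model is \emph{approachable} if it is the union of a chain
of length $\omega$.
A \emph{filtration} of a set of size $\kappa$ is a continuous increasing
$\kappa$-sequence of small sets with that union.
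Two filtrations of a set agree on a club.
If $D$ is a set of ordinals, $\acc(D)$ is the set of its limit points below
$\sup(D)$.
Forcings have largest elements, and a forcing is \emph{distributive} if every
small family of dense open sets has dense intersection.
See \cite{Jech} for background.

\section{Oracles and the Mapping Reflection Principle}
\label{def:sec}

We start with Moore's definitions, reading ``small'' for ``countable.''

\begin{defn}
Let $|X|\geq\kappa$.
A set $\Sigma\subseteq[X]^{<\kappa}$ is \emph{open} if each $y\in\Sigma$ has a
finite subset $a$ such that $\Sigma$ contains every $y'$ with
$a\subseteq y'\subseteq y$.
It is \emph{$M$-stationary} if it meets $E\cap M$ for every club
$E\subseteq[X]^{<\kappa}$ in $M$.
A function $\Sigma$ is an \emph{open stationary set mapping} if, for some $X$,
$z$, and $\theta$ with $z$ and $\Pcal([X]^{<\kappa})$ in $H(\theta)$, it
assigns an open $M$-stationary subset of $[X]^{<\kappa}$ to each approachable
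$M\prec H(\theta)$ containing $X$ and $z$.
\end{defn}

A chain $\seq{N_\xi}$ in $H(\theta)$ with $X,z\in N_0$ \emph{reflects}
$\Sigma$ at an index $\nu$ of cofinality $\omega$ if
$N_\xi\cap X\in\Sigma(N_\nu)$ for all sufficiently large $\xi<\nu$.
The following observation will be used to check openness.
If $y$ is a nonempty set of ordinals and $\sup(y)$ is neither an element nor a
limit point of $K$, then $[\gamma,\sup(y)]$ is disjoint from $K$ for some
$\gamma\in y$.

One cannot ask for reflection on a stationary set fixed in advance.

\begin{example}
Let $T\subseteq\kappa$ be a stationary set of ordinals of cofinality $\omega$.
By Shelah's club guessing theorem (see \cite{AM}), there are cofinal sets
$C_\xi\subseteq\xi$ of ordertype $\omega$, for $\xi<\kappa$ of cofinality
$\omega$, such that each club in $\kappa$ contains some $C_\xi$ with $\xi\in T$.
Let $\Sigma(M)$ consist of the nonempty bounded $y\subseteq\kappa_M$ with
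$\sup(y)\notin C_{\kappa_M}$.
This mapping is open stationary.
For any chain of length $\kappa$, the club $\{\kappa_{N_\nu}:\nu<\kappa\}$ is
guessed, so reflection fails at some limit $\nu$ with $\kappa_{N_\nu}\in T$.
\end{example}

The set on which reflection occurs must therefore depend on the chain.
Let $h:S\to\kappa$, where $S\subseteq\kappa$ consists of ordinals of
cofinality $\omega$.

\begin{defn}
The function $h$ \emph{guesses} an ordinal $\delta\geq\kappa$ if the following
holds.
For every $F$ mapping finite sequences from $[\delta]^{<\kappa}$ into
$[\delta]^{<\kappa}$, there are $x_n\in[\delta]^{<\kappa}$ $(n<\omega)$ with
$x_n\cup F(x_0,\dots,x_n)\subseteq x_{n+1}$ whose union $x$ satisfies
$$x\cap\kappa\in S\quad\text{and}\quad h(x\cap\kappa)=\otp(x).$$
The set $S$ is \emph{avoidable} if there are clubs $D_\xi\subseteq\xi$, for
limit $\xi<\kappa$, such that $\eta\in\acc(D_\xi)$ implies
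$D_\eta=D_\xi\cap\eta$ and $\eta\notin S$.
Finally, $h$ is an \emph{oracle} if $S$ is avoidable and $h$ guesses every
$\delta\geq\kappa$.
\end{defn}

\begin{defn}
A small set of ordinals $x$ is \emph{predicted} if $\xi=x\cap\kappa$ is in $S$
and $h(\xi)=\otp(x)+i$ for some $i<\xi$.
A forcing $P$ is \emph{$h$-closed at} $\beta\geq\kappa$ if there is a map
$d:P\to[\beta]^{<\kappa}$ such that:
\begin{enumerate}
\item $q\leq p$ implies $d(p)\subseteq d(q)$;
\item for each small $x\subseteq\beta$, the set of $p$ with $x\subseteq d(p)$
is dense;
\item a descending sequence $\seq{p_i}$ of length less than $\kappa$ has a
lower bound whenever $\bigcup_i d(p_i)$ is not predicted.
\end{enumerate}
We say that $P$ is \emph{$h$-closed} if it is $h$-closed at $\kappa^+$.
\end{defn}

\begin{example}\label{closed:ex}
If $P$ is ${<}\kappa$-closed, then $P\times([\beta]^{<\kappa},\supseteq)$ is
$h$-closed at $\beta$.
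The second factor is directed, so this product is equivalent to $P$.
\end{example}

Here is the reflection principle.
\begin{description}
\item[$\MRP(h)$]
The function $h$ is an oracle, and for each open stationary set mapping
$\Sigma$ there is a chain $\seq{N_\nu:\nu<\kappa}$ which reflects $\Sigma$ at
every limit $\nu$ such that $N_\nu\cap\kappa^+$ is predicted.
\end{description}
Such a $\nu$ has cofinality $\omega$, so that $\Sigma(N_\nu)$ is defined.

\begin{lem}\label{guess:lem}
\
\begin{enumerate}
\item If $h$ guesses $\delta$ and $z,\delta\in H(\theta)$, then there is an
approachable $N\prec H(\theta)$ containing $z$ and $\delta$ with
$h(\kappa_N)=\otp(N\cap\delta)$.
\item For such an $N$, if $\beta\geq\kappa$ is in $N$ and $N\cap\beta$ is
predicted, then $\beta\leq\delta<\beta+\kappa$.
\item If $h$ is an oracle, $\seq{x_\nu}$ is a filtration of
$\delta\in[\kappa,\kappa^+)$, and $i<\kappa$, then there are stationarily many
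$\nu>i$ with $x_\nu\cap\kappa=\nu\in S$ and $h(\nu)=\otp(x_\nu)+i$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), recursively assign to each finite sequence a model
$N(x_0,\dots,x_n)$ containing $z$, $\delta$, $x_n$, and the models assigned to
its proper initial segments.
Apply guessing to $F(\vec x)=N(\vec x)\cap\delta$ and take the union of the
models along the resulting sequence.

For (2), note that $\gamma\mapsto\otp(N\cap\gamma)$ is strictly increasing on
the ordinals of $N$ and that
$\otp(N\cap(\beta+\kappa))=\otp(N\cap\beta)+\kappa_N$.

For (3), apply (1) to $\delta+i$, putting the filtration, $i$, and a given
club into $N$.
Then $\nu=\kappa_N$ is in the club, $N\cap\delta=x_\nu$, and
$\otp(N\cap(\delta+i))=\otp(x_\nu)+i$.
\end{proof}

If $\seq{N_\nu:\nu<\kappa}$ is a chain, then $\seq{N_\nu\cap\kappa^+}$ is a
filtration of an ordinal.
Thus the reflection in $\MRP(h)$ occurs at stationarily many $\nu$.

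To show that a forcing makes $h$ guess $\delta$, we will use the following
criterion.
Given a condition $p$ and a name $\dot F$ for a function as in the definition,
it is enough to find $q\leq p$ and $N$ as in Lemma \ref{guess:lem}(1) such that
\begin{itemize}
\item[$(*)$] for each finite sequence $\vec x\in N$ of small subsets of
$\delta$, there is a small $y\in N$ with $q\Vdash\dot F(\vec x)\subseteq y$.
\end{itemize}
Indeed, if $N$ is the union of the chain $\seq{N_n}$, then $q$ forces that a
sufficiently sparse subsequence of $\seq{N_n\cap\delta}$ is as required.

\begin{lem}\label{chain:lem}
Suppose that $S$ is avoidable, $\sigma<\kappa$ is regular, and
$z\in H(\theta)$.
There is a chain $\seq{N_i:i\leq\sigma}$ with $z\in N_0$ such that no
$\kappa_{N_i}$ is in $S$ and $\seq{N_j:j\leq i}\in N_{i+1}$ for all $i<\sigma$.
\end{lem}

\begin{proof}
Take a chain $\seq{M_\xi:\xi<\kappa}$ with $z,\seq{D_\xi}\in M_0$ and
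$\seq{M_\eta:\eta\leq\xi}\in M_{\xi+1}$.
Let $C$ be the club of $\xi$ with $M_\xi\cap\kappa=\xi$, and pick
$\xi\in\acc(C)$ of cofinality $\max(\sigma,\omega_1)$.
The closed set $(C\cap\acc(D_\xi))\cup\{\xi\}$ is disjoint from $S$.
Let $\xi_i$ be its $i$th element and put $N_i=M_{\xi_i}$.
For $i<\sigma$ we have $\{\xi_j:j<i\}=C\cap\acc(D_{\xi_i})$, so
$\seq{N_j:j\leq i}$ can be computed in $M_{\xi_i+1}$.
\end{proof}

\section{$\FA(h)$ is consistent}
\label{con:sec}

In this section we prove Theorem \ref{con:thm}.
First we need an oracle.

\begin{lem}\label{add:lem}
There is a distributive forcing of size $\kappa^{<\kappa}$ which adds an
oracle.
\end{lem}

\begin{proof}
A condition specifies $h$ and $\seq{D_\xi}$, subject to the requirements for
avoidability, up to and including some limit ordinal below $\kappa$, its
\emph{top}.
The order is end extension.
This forcing is $\kappa$-strategically closed by the usual strategy.
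The player who moves at limits keeps her tops out of $S$.
If her last top was $\zeta$ and the current top is $\eta$, she plays
$D_{\eta+\omega}=D_\zeta\cup\{\zeta\}\cup(\eta,\eta+\omega)$, and at limits
she takes the union of her clubs.

Let $p_0$, $\delta$, and $\dot F$ be given and put $x_0=\emptyset$.
Choose $p_{n+1}\leq p_n$ which decides $\dot F(x_0,\dots,x_n)$ to be $y_n$ and
whose top $\eta_{n+1}$ exceeds both $\sup(x_n\cap\kappa)$ and the top of $p_n$.
Put $x_{n+1}=x_n\cup y_n\cup\eta_{n+1}$.
If $x=\bigcup_n x_n$, then $x\cap\kappa$ is the ordinal $\xi=\sup_n\eta_{n+1}$.
Extend all the $p_n$ by setting $D_\xi=\{\eta_{n+1}:n<\omega\}$ and
$h(\xi)=\otp(x)$.
\end{proof}

Now fix $h$ with avoidable domain.
A \emph{mixed iteration} of length $\alpha$ is given by a set
$I\subseteq\alpha$ of nonzero multiples of $\kappa$ and by $\Pbb_\gamma$-names
$\dot R_\gamma$ $(\gamma<\alpha)$.
For $\gamma\in I$, $\dot R_\gamma$ is forced to be $h$-closed at $\gamma$, with
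witness $\dot d_\gamma$.
For $\gamma\notin I$ it is forced to be c.c.c.
A condition in $\Pbb_\alpha$ is a partial function $p$ on $\alpha$ such that
$\dom(p)\cap I$ is small, $\dom(p)\setminus I$ is finite, and each $p(\gamma)$
is forced by the trivial condition to be in $\dot R_\gamma$.
As usual, $q\leq p$ if $\dom(p)\subseteq\dom(q)$ and
$q\rest\gamma\Vdash q(\gamma)\leq p(\gamma)$ for all $\gamma\in\dom(p)$.

Let $\Tbb_\alpha$ be the suborder of conditions whose domain is contained in
$I$.
The letter $t$ will denote such conditions, and $s$ will denote conditions with
domain disjoint from $I$.
Thus the conditions are exactly the unions $t\cup s$, and $t'\leq t$ implies
$t'\cup s\leq t\cup s$.
A condition \emph{bounds} a name if it forces the name to be a subset of some
fixed small set in the ground model.

\begin{lem}\label{it:lem}
Every mixed iteration has the following properties.
\begin{enumerate}
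\item $\Tbb_\alpha$ is distributive.
\item Given $t$ and $s_i$ $(i<\omega_1)$, two of the conditions $t\cup s_i$ are
compatible.
\item If $\tau$ is a $\Pbb_\alpha$-name for an ordinal, then densely many
$t\in\Tbb_\alpha$ force $\tau$ into some fixed countable set.
\end{enumerate}
Consequently $\Pbb_\alpha$ preserves the regular cardinals up to and including
$\kappa$, and each name for a small set of ordinals is bounded by densely many
$t\in\Tbb_\alpha$.
\end{lem}

\begin{proof}
The last sentence follows by applying (1) and (3) to the length and the values
of a sequence of ordinals.
We prove (1)--(3) by induction on $\alpha$.

Call $\beta\leq\alpha$ \emph{good} if, for any small family of pairs
$(\gamma,\dot x)$ with $\gamma<\beta$ and $\dot x$ a $\Pbb_\gamma$-name for a
small set of ordinals, there are densely many $t\in\Tbb_\beta$ such that
$t\rest\gamma$ bounds $\dot x$ for every pair in the family.
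By induction, every $\beta<\alpha$ is good.
For a model $N$, call $t'\in\Tbb_\alpha$ an \emph{$(N,\beta)$-step} from $t$ if
$t'\leq t$, the two agree on $[\beta,\alpha)$, and
\begin{itemize}
\item[(a)] each $\gamma\in I\cap N\cap\beta$ is in $\dom(t')$ and
$t'\rest\gamma\Vdash N\cap\gamma\subseteq\dot d_\gamma(t'(\gamma))$;
\item[(b)] $t'\rest\gamma$ bounds $\dot d_\gamma(t(\gamma))$ for each
$\gamma\in\dom(t)\cap\beta$.
\end{itemize}
If $\beta$ is good, such a step exists with $t'\rest\beta$ in any prescribed
dense subset of $\Tbb_\beta$.

\medskip
\noindent\emph{Claim 1.}
Let $\sigma<\kappa$ be a limit ordinal and $\seq{N_i:i\leq\sigma}$ a chain in a
large $H(\theta)$, with the iteration in $N_0$.
Let $\seq{\beta_i:i<\sigma}$ be nondecreasing with supremum $\beta\leq\alpha$.
Suppose that $t_i\in N_\sigma$ $(i<\sigma)$ are descending and agree on
$[\beta,\alpha)$, and that $t_{i+1}$ is an $(N_i,\beta_i)$-step from $t_i$.
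If $N_\sigma\cap\gamma$ is not predicted for any $\gamma\in I\cap N_\sigma$,
then the $t_i$ have a lower bound in $\Tbb_\alpha$ which agrees with them on
$[\beta,\alpha)$.

\medskip
Define the lower bound $t$ by recursion on
$\gamma\in\beta\cap\bigcup_i\dom(t_i)$.
Such a $\gamma$ is in $N_\sigma$.
The condition $t\rest\gamma$ forces that the $t_i(\gamma)$ are descending and
that
$$\textstyle\bigcup_i\dot d_\gamma(t_i(\gamma))=N_\sigma\cap\gamma.$$
One inclusion comes from (a).
The other comes from (b), since by elementarity the bounding sets can be taken
in $N_\sigma$.
So we can let $t(\gamma)$ be a name which $t\rest\gamma$ forces to be a lower
bound.
This proves the claim.

\medskip
\noindent\emph{Claim 2.}
Let $\sigma<\kappa$ be regular, let $\seq{\beta_i:i<\sigma}$ be a nondecreasing
sequence of good ordinals, and let $U_i\subseteq\Tbb_{\beta_i}$ be dense open.
Every $t_0\in\Tbb_\alpha$ has an extension $t$ with $t\rest\beta_i\in U_i$ for
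all $i$.

\medskip
Take a chain as in Lemma \ref{chain:lem} such that $N_0$ contains all of these
data, the iteration, and a well ordering of $\Tbb_\alpha$.
Let $t_{i+1}$ be the least $(N_i,\beta_i)$-step from $t_i$ with
$t_{i+1}\rest\beta_i\in U_i$.
At a limit $i\leq\sigma$, take the least lower bound which agrees with $t_0$
from $\sup_{j<i}\beta_j$ on.
For $j<\sigma$ the condition $t_j$ is definable from $\seq{N_k:k<j}$ and
parameters in $N_0$, and so belongs to $N_{j+1}$.
Since $\kappa_{N_i}\notin S$, Claim 1 shows that the lower bounds exist.
Then $t_\sigma$ is as claimed.

\medskip
It follows that $\alpha$ is good.
If the ordinals $\gamma$ in a given small family are all at most some
$\gamma_0<\alpha$, use the induction hypothesis up to $\gamma_0$.
Otherwise $\alpha$ is a limit of cofinality $\sigma<\kappa$.
In that case use Claim 2 with $\beta_i<\alpha$ cofinal and with $U_i$ taking
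care of the pairs with $\gamma<\beta_i$.
Now Claim 2 with all $\beta_i=\alpha$ gives (1), because the least size of a
counterexample to distributivity is regular.

For (2), suppose first that $\alpha$ is a limit.
We may assume that the domains of the $s_i$ form a $\Delta$-system with root
contained in some $\gamma<\alpha$.
If $p\in\Pbb_\gamma$ extends $(t\cup s_i)\rest\gamma$ and
$(t\cup s_j)\rest\gamma$, where $i\neq j$, then
$p\cup((t\cup s_i\cup s_j)\rest[\gamma,\alpha))$ extends $t\cup s_i$ and
$t\cup s_j$.
The case $\alpha=\gamma+1$ with $\gamma\in I$ is immediate.
If $\alpha=\gamma+1$ with $\gamma\notin I$, let $\dot Y$ name the set of $i$
such that $s_i\rest\gamma$ is in the generic filter.
By (3) for $\gamma$, there are $t'\leq t\rest\gamma$ and $i<\omega_1$ such that
$t'$ forces $\dot Y$ to be either contained in $i$ or unbounded in $\omega_1$.
Then $t'\cup(s_i\rest\gamma)$ forces that $\dot Y$ is uncountable.
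It therefore forces that two of the $s_j(\gamma)$ with $j\in\dot Y$ are
compatible, where a missing value is read as the largest element.
This gives (2).

For (3), let $K\subseteq\Tbb_\alpha$ be generic.
Let $Z$ be the set of $\zeta$ such that $t\cup s\Vdash\tau=\zeta$ for some
$t\in K$ and some $s$.
Suppose that $Z$ has distinct elements $\zeta_i$ $(i<\omega_1)$, with witnesses
$t_i$ and $s_i$.
By (1) and $\kappa>\omega_1$, these sequences are in the ground model and some
$t\in K$ is below every $t_i$.
The conditions $t\cup s_i$ then contradict (2).
So $Z$ is a countable set in the ground model, and densely many $t$ decide it.

We check that if $t$ forces $\dot Z=Z$ in $\Tbb_\alpha$, then it forces
$\tau\in Z$ in $\Pbb_\alpha$.
Suppose that $p\leq t$ forces $\tau=\zeta$, and let $s=p\rest(\alpha\setminus I)$.
For $\gamma\in\dom(p)\cap I$, let $t'(\gamma)$ name $p(\gamma)$, except that it
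names $t(\gamma)$ in the event that $t(\gamma)$ is defined and
$p(\gamma)\not\leq t(\gamma)$.
Then $t'\leq t$, and an induction on coordinates shows that $t'\cup s\leq p$.
Hence $t'$ forces $\zeta\in\dot Z$, and so $\zeta\in Z$.
\end{proof}

\begin{lem}\label{pres:lem}
Let $\Pbb_\alpha$ be a mixed iteration.
\begin{enumerate}
\item If $h$ guesses $\delta$ and no $\beta\in I$ satisfies
$\beta\leq\delta<\beta+\kappa$, then $\Pbb_\alpha$ forces that $h$ guesses
$\delta$.
\item If $h$ is an oracle and, for each $\beta\in I$, $\Pbb_{\beta+1}$ forces
that $h$ guesses every element of $[\beta,\beta+\kappa)$, then $\Pbb_\alpha$
forces that $h$ is an oracle.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), let $p=t_0\cup s$ and $\dot F$ be given.
Take $N=\bigcup_nN_n$ as in Lemma \ref{guess:lem}(1), with $\delta$, $p$,
$\dot F$, and the iteration in $N_0$.
Choose $t_{n+1}\in N_{n+1}$ to be an $(N_n,\alpha)$-step from $t_n$ which lies
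in all dense open subsets of $\Tbb_\alpha$ belonging to $N_n$.
By Lemma \ref{guess:lem}(2), $N\cap\gamma$ is not predicted for any
$\gamma\in I\cap N$.
Claim 1 gives a lower bound $t$, and $q=t\cup s$ satisfies $(*)$ by Lemma
\ref{it:lem}.

For (2), it remains to consider $\delta\in[\beta,\beta+\kappa)$ with
$\beta\in I$.
This $\beta$ is unique.
In the extension by $\Pbb_{\beta+1}$, the function $h$ guesses $\delta$ and
each small set of ordinals is covered by a small ground model set.
Because of this covering, the usual factorization of an iteration
\cite[\S5]{Baum} shows that the quotient is equivalent to the mixed iteration
of the remaining iterands as computed in that extension.
Now apply (1) there, with $I\setminus(\beta+1)$ in place of $I$.
\end{proof}

Iterations with just one nontrivial iterand give three useful facts.
First, $h$-closed forcings are distributive.
Second, ${<}\kappa$-closed forcings preserve oracles, since $\beta$ is arbitrary
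in Example \ref{closed:ex}.
Third, c.c.c.\ forcings preserve oracles.
In particular, Martin's Axiom together with the existence of an oracle does not
bound the continuum.

\begin{proof}[Proof of Theorem \ref{con:thm}]
Let $\lambda>\kappa$ be supercompact.
By Lemma \ref{add:lem} we may assume that there is an oracle $h$.
Fix a Laver function $\ell:\lambda\to V_\lambda$ \cite{Laver} and define a
mixed iteration of length $\lambda$ as follows.
Put an inaccessible $\beta>\kappa$ into $I$ if $\ell(\beta)$ is a triple
$(\dot P,\dot d,\dot Q)$ such that
\begin{itemize}
\item $\Pbb_\beta$ forces that $\dot P$ is $h$-closed at $\beta$, with witness
$\dot d$, and
\item $\Pbb_\beta*\dot P$ forces that $h$ guesses every element of
$[\beta,\beta+\kappa)$ and that $\dot Q$ is c.c.c.
\end{itemize}
In this case let $\dot R_\beta=\dot P$ and $\dot R_{\beta+1}=\dot Q$.
All other iterands are trivial.
Let $G\subseteq\Pbb_\lambda$ be generic.
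By the two preceding lemmas, cofinalities up to and including $\kappa$ are
preserved and $h$ is an oracle in $V[G]$.
A $\Delta$-system argument shows that $\Pbb_\lambda$ is $\lambda$-c.c.

In $V[G]$, suppose that $P$ is $h$-closed at $\lambda$ and preserves the
oracle, that $\dot Q$ is c.c.c., and that $\Dcal$ consists of fewer than
$\lambda$ dense subsets of $P*\dot Q$.
Choose a triple of names for $P$, its witness, and $\dot Q$ for which the two
displayed requirements hold at $\lambda$.
This is possible by mixing with the trivial forcing $[\lambda]^{<\kappa}$.
Take $j:V\to M$ with critical point $\lambda$ such that $j(\ell)(\lambda)$ is
this triple and $M$ is closed under sufficiently long sequences.
The requirements refer only to sets of bounded rank, so they hold in $M$.
Thus $j(\Pbb_\lambda)$ begins with $\Pbb_\lambda*\dot P*\dot Q$.

Extend $G$ to a generic $G'\subseteq j(\Pbb_\lambda)$, let $H$ be the induced
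generic for $P*\dot Q$, and lift $j$ to $V[G]\to M[G']$.
By the closure of $M$, the set $j''H$ is in $M[G']$.
It generates a filter meeting every member of $j(\Dcal)=j''\Dcal$.
By elementarity, a filter in $V[G]$ meets every member of $\Dcal$.

Applying this to $\Coll(\kappa,\gamma)\times[\lambda]^{<\kappa}$ for each
$\gamma<\lambda$ shows that $\lambda=\kappa^+$ in $V[G]$.
So what we have verified is $\FA(h)$.
\end{proof}

\section{$\FA(h)$ implies $\MRP(h)$}
\label{mrp:sec}

Taking $P$ to be trivial shows that $\FA(h)$ implies $\MA_\kappa$.
For the rest of Theorem \ref{mrp:thm}, Moore's proof of properness turns into a
proof that the oracle is preserved.

\begin{proof}[Proof of Theorem \ref{mrp:thm}]
Let $\Sigma$ be open stationary, with associated $X$, $z$, and $\theta$.
Let $P_\Sigma$ consist of the empty sequence and of the chains
$\seq{N_\nu:\nu\leq\alpha}$ in $H(\theta)$, with $\alpha<\kappa$ and
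$X,z\in N_0$, which reflect $\Sigma$ at each limit $\nu\leq\alpha$ such that
$N_\nu\cap\kappa^+$ is predicted.
Order it by end extension.
Let $d(p)$ be the intersection of the last model of $p$ with $\kappa^+$, and
$d(\emptyset)=\emptyset$.
There is no requirement at successor indices or at unpredicted limits, so $d$
witnesses that $P_\Sigma$ is $h$-closed.
In particular $P_\Sigma$ is distributive.
The generic chain covers $\kappa$, which remains regular, and hence has length
$\kappa$.
So for each $\alpha<\kappa$ the conditions longer than $\alpha$ are dense, and
a filter meeting these sets gives the chain we want.

It remains to see that $P_\Sigma$ forces $h$ to guess a given $\delta$.
Fix $p_0$ and $\dot F$, and a regular $\chi$ with $H(\theta)$ and
$\Pcal(P_\Sigma)$ in $H(\chi)$.
Take $M=\bigcup_nM_n$ as in Lemma \ref{guess:lem}(1), in a still larger
structure, with $H(\chi)$ and all of the objects above in $M_0$.
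Then $M'=M\cap H(\theta)$ is in the domain of $\Sigma$.

Suppose that $p_n\in M$ has been chosen.
The intersection $U_n$ of the dense open subsets of $P_\Sigma$ in $M_n$ is
dense and belongs to $M$.
The projection of a club contains a club, so $M'$ contains a club
$E\subseteq[X]^{<\kappa}$ all of whose elements have the form $N\cap X$ for a
model $N\prec H(\chi)$ containing $H(\theta)$, $X$, $z$, $P_\Sigma$, $U_n$, and
$p_n$.
Pick $y\in E\cap\Sigma(M')\cap M'$, such a model $N\in M$ with $N\cap X=y$, and
a finite $a\subseteq y$ as in the definition of openness.
Inside $N$, lengthen $p_n$ by one model containing $a$ and then extend to some
$p_{n+1}\in U_n$.
Each model added in this way is an element of $N$, hence a subset of $N$, and
it includes $a$.
Its intersection with $X$ is therefore in $\Sigma(M')$.

By density, the models occurring in the $p_n$ have union $M'$.
Putting $M'$ on top of $\bigcup_np_n$ gives a chain $q$ which reflects $\Sigma$
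at its last index, so $q$ is a condition.
If $\vec x\in M_n$, then $p_{n+1}$ decides $\dot F(\vec x)$, and the value lies
in $M$.
Thus $q$ and $M$ satisfy $(*)$.
\end{proof}

\section{$\MRP(h)$ and the continuum}
\label{c:sec}

We will use the coloring from \cite[\S4]{Moore}.
For each $\xi<\kappa$ of cofinality $\omega$, fix a cofinal
$C_\xi\subseteq\xi$ of ordertype $\omega$.
If $x$ is a small set of ordinals whose ordertype has cofinality $\omega$, let
$C_x$ be the image of $C_{\otp(x)}$ under the increasing enumeration of $x$.
For $y\subseteq x$ bounded in $x$, put
$$w(y,x)=|C_x\cap\sup(y)|.$$
This natural number is monotone in $y$ and is attained on a finite subset of
$y$.
Suppose also that $x\cap\kappa$ is an ordinal of cofinality $\omega$ in which
$y\cap\kappa$ is bounded.
Then set $c(y,x)=1$ if $w(y\cap\kappa,x\cap\kappa)<w(y,x)$, and $c(y,x)=0$
otherwise.

\begin{defn}
An ordinal $\delta$ \emph{codes} $f:\kappa\to2$ if it has a filtration
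$\seq{x_\nu:\nu<\kappa}$ with the following properties.
Both $\seq{x_\nu\cap\kappa}$ and $\seq{\sup(x_\nu)}$ are strictly increasing
sequences of ordinals.
Whenever $\nu$ is a limit, $i<x_\nu\cap\kappa\in S$, and
$h(x_\nu\cap\kappa)=\otp(x_\nu)+i$, we have $c(x_\xi,x_\nu)=f(i)$ for all
sufficiently large $\xi<\nu$.
\end{defn}

\begin{prop}\label{code:prop}
Suppose that $h$ is an oracle and that every $f:\kappa\to2$ is coded by an
ordinal.
Then $2^\kappa=\kappa^+$, there is a well ordering of $\Pcal(\kappa)$ definable
over $H(\kappa^+)$ from $h$ and $\seq{C_\xi}$, and $L(\Pcal(\kappa))$ satisfies
the Axiom of Choice.
\end{prop}

\begin{proof}
Suppose that $\delta$ codes both $f$ and $g$, and let $i<\kappa$.
The two filtrations agree on a club.
By Lemma \ref{guess:lem}(3), this club has a limit point $\nu>i$ with
$x_\nu\cap\kappa=\nu\in S$ and $h(\nu)=\otp(x_\nu)+i$.
For a large enough $\xi<\nu$ in the club, $f(i)=c(x_\xi,x_\nu)=g(i)$.
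So sending $f$ to its least code is a definable injection into $\kappa^+$.
It belongs to $L(\Pcal(\kappa))$ because $H(\kappa^+)$ does.
\end{proof}

\begin{thm}\label{code:thm}
$\MRP(h)$ implies that every $f:\kappa\to2$ is coded by an ordinal.
\end{thm}

This rests on the next lemma.

\begin{lem}
Let $M\prec H(\theta)$ be approachable, with $\theta$ large, and let $e<2$.
The set $\Sigma_e(M)$ of those $y$ for which $c(y,M\cap\kappa^+)$ is defined and
equal to $e$ is open and $M$-stationary in $[\kappa^+]^{<\kappa}$.
\end{lem}

Granting the lemma, let $\Sigma^f(M)=\Sigma_{f(i)}(M)$ if $\kappa_M\in S$ and
$h(\kappa_M)=\otp(M\cap\kappa^+)+i$, and let $\Sigma^f(M)=\Sigma_0(M)$ if there
is no such $i$.
If $\seq{N_\nu}$ is the chain which $\MRP(h)$ provides for $\Sigma^f$, then the
sets $N_\nu\cap\kappa^+$ witness that their union codes $f$.
This gives Theorem \ref{code:thm}.
Since $\MA_\kappa$ implies $2^\omega>\kappa$, it also gives all of Theorem
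\ref{c:thm} but its last sentence.
We now prove the lemma.

\begin{proof}
Let $x=M\cap\kappa^+$.
As $M$ is approachable, $\kappa_M$ and $\otp(x)$ have cofinality $\omega$.
For openness, given $y$, take a finite subset on which both values of $w$ are
attained and use monotonicity.

Let $E\subseteq[\kappa^+]^{<\kappa}$ be a club in $M$.
In $M$, choose sets $y_\beta\in E$ with $\beta\in y_\beta$, for
$\beta<\kappa^+$.
For each $\beta\in x$, the set $y_\beta$ is in $M$ and $c(y_\beta,x)$ is
defined.

There is a $\gamma<\kappa_M$ such that $y_\beta\cap\kappa\subseteq\gamma$ for
unboundedly many $\beta<\kappa^+$, and hence for unboundedly many $\beta$ in
$x$.
For these $\beta$, the numbers $w(y_\beta\cap\kappa,\kappa_M)$ are bounded and
the numbers $w(y_\beta,x)$ are not.
So $\Sigma_1(M)$ meets $E\cap M$.

There is also a $\gamma\in x$ such that $y_\beta\subseteq\gamma$ for all
$\beta<\kappa$.
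As $\beta$ ranges over $\kappa_M$, the numbers $w(y_\beta,x)$ are bounded and
the numbers $w(y_\beta\cap\kappa,\kappa_M)$ are not.
So $\Sigma_0(M)$ meets $E\cap M$.
\end{proof}

\section{Related forcing axioms and the continuum}

The \emph{bounded form} of $\FA(h)$ says that $h$ is an oracle and that a
$\Sigma_1$-statement with parameters in $H(\kappa^+)$ is true whenever it is
forced by some $P*\dot Q$ as in $\FA(h)$.
By Bagaria's characterization of bounded forcing axioms \cite{Bagaria}, it
follows from $\FA(h)$ and implies $\MA_\kappa$.
The existence of a code for $f$ is $\Sigma_1$ in $f$, $h$, and $\seq{C_\xi}$.
It is forced by $P_{\Sigma^f}$, which Section \ref{mrp:sec} shows to be in the
class using only that $h$ is an oracle.
Proposition \ref{code:prop} now completes the proof of Theorem \ref{c:thm}.

One might hope to do without the oracle by using only ${<}\kappa$-closed
forcings.
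The next proposition shows that this gives no bound on the continuum.

\begin{prop}
$\MA_\kappa$ implies the forcing axiom for ${<}\kappa$-closed$\,*\,$c.c.c.\
forcings and $\kappa$ dense sets.
\end{prop}

\begin{proof}
Take a chain $\seq{N_\nu:\nu<\kappa}$, with
$\seq{N_\xi:\xi\leq\nu}\in N_{\nu+1}$, such that $N_0$ contains $P*\dot Q$ and
the list of dense sets, which we may take to be open.
Choose descending $p_\nu\in N_{\nu+1}$ with $p_{\nu+1}$ in all dense open
subsets of $P$ in $N_\nu$.
Let $Q^*$ consist of the names in $\bigcup_\nu N_\nu$ for elements of $\dot Q$,
with $q'\leq q$ if some $p_\nu$ forces this.
Any $\omega_1$ elements of $Q^*$ lie in a single $N_\nu$.
Then $p_{\nu+1}$ decides the compatibility of each pair, and it cannot force
them to form an antichain.
By elementarity two of them are compatible in $Q^*$, so $Q^*$ is c.c.c.
For each $D$ on the list, $\{q\in Q^*:\exists\nu\ (p_\nu,q)\in D\}$ is dense.
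A filter on $Q^*$ meeting these sets, together with the $p_\nu$, generates the
required filter.
\end{proof}

The plus version behaves differently.
It adds that, given a $P*\dot Q$-name $\dot T$ for a stationary subset of
$\kappa$, the filter $g$ can be chosen so that
$\{\nu:\exists r\in g\ (r\Vdash\nu\in\dot T)\}$ is stationary.
We will follow Todor\v{c}evi\'c's way of bounding the continuum by stationary
reflection.
It needs a version for approachable models of a theorem of Baumgartner and
Taylor \cite{BT}.

\begin{lem}\label{many:lem}
If $z\in H(\chi)$, where $\chi>\kappa^+$ is regular, then there are at least
$2^\omega$ sets $M\cap\kappa^+$ with $M\prec H(\chi)$ approachable and $z\in M$.
\end{lem}

\begin{proof}
Let $\seq{K_\alpha:\alpha<\kappa^+}$ be a continuous increasing sequence of
elementary submodels of a larger structure, each of size $\kappa$, with
$z,\kappa,H(\chi)\in K_0$ and $\kappa\cup\alpha\subseteq K_\alpha$.
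For $\alpha$ of cofinality $\omega$, choose a chain of models
$N^\alpha_n\prec H(\chi)$ $(n<\omega)$, each in $K_\alpha$ and containing $z$,
whose union $M^\alpha$ is cofinal in $\alpha$.
By pressing down, for each $n$ any stationary set of such $\alpha$ has a
stationary subset on which $N^\alpha_n$ is constant.

If $Z$ is such a stationary set, there is a $\beta$ for which both
$\{\alpha\in Z:\beta\in M^\alpha\}$ and its complement in $Z$ are stationary.
Indeed, by pressing down the first set is stationary for unboundedly many
$\beta<\kappa^+$.
If the complement were nonstationary for $\kappa$ of these, some $M^\alpha$
would not be small.

We can therefore build a binary tree of stationary sets $Z_u$
$(u\in2^{<\omega})$, decreasing along branches, and ordinals $\beta_u$ as
follows.
The first $|u|$ models are constant on $Z_u$.
On $Z_{u^\frown0}$ we have $\beta_u\in N^\alpha_n$ for a fixed $n$, and on
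$Z_{u^\frown1}$ we have $\beta_u\notin M^\alpha$.
Each branch determines a chain of length $\omega$, and the unions for two
branches which split at $u$ disagree about $\beta_u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plus:thm}]
The axiom implies $\MA_\kappa$, so $2^\omega\geq\kappa^+$.
Suppose that $2^\omega>\kappa^+$.
Fix a filtration of each $\delta\in[\kappa,\kappa^+)$ and let $\Zcal$ be the
set of all their terms, so that $|\Zcal|\leq\kappa^+$.
Let $P$ be the ${<}\kappa$-closed forcing which adds a chain
$\seq{N_\nu:\nu<\kappa}$ in $H(\kappa^{++})$ by initial segments of successor
length.
Let $\dot T$ name $\{\nu:N_\nu\cap\kappa^+\notin\Zcal\}$.

Given $p_0$ and a name $\dot C$ for a club, Lemma \ref{many:lem} yields an
approachable $M=\bigcup_nM_n$, with $P,p_0,\dot C\in M_0$, such that
$M\cap\kappa^+\notin\Zcal$.
Choose descending $p_{n+1}\in M_{n+1}$ in all dense open sets of $M_n$.
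Their union has length $\kappa_M$, and putting $M\cap H(\kappa^{++})$ on top
forces $\kappa_M\in\dot C\cap\dot T$.
So $\dot T$ is forced to be stationary.
The axiom now gives a filtration of some $\delta<\kappa^+$ with stationarily
many terms outside $\Zcal$, which is impossible.

For consistency, repeat the proof of Theorem \ref{con:thm} with $h=\emptyset$,
dropping the requirement about guessing.
The empty set is avoidable and no set is predicted, so Lemma \ref{it:lem}
applies and $\Tbb_\alpha$ is ${<}\kappa$-closed.
Such an iteration preserves stationary subsets of $\kappa$.
To see this, let $t_0\cup s$ and a name $\dot C$ for a club be given.
Choose descending $t_\xi$ $(\xi<\kappa)$ and $f:\kappa\to\kappa$ such that
$t_{\xi+1}$ forces $\dot C$ to meet $(\xi,f(\xi))$.
Then $t_\eta\cup s$ forces $\eta\in\dot C$ for every nonzero limit $\eta$ closed
under $f$.
Applying this to the tail of $j(\Pbb_\lambda)$, we see that $\dot T^H$ is still
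stationary in $M[G']$.
The interpretation of $j(\dot T)$ by the filter generated by $j''H$ contains
this set, and elementarity finishes the proof.
\end{proof}

\section{$\MRP(h)$, $\square(\lambda)$, and $\SCH$}
\label{sq:sec}

It remains to prove Theorem \ref{sq:thm}, so assume $\MRP(h)$.
Let $\lambda>\kappa$ be regular.
\begin{description}
\item[$\square(\lambda)$]
There are clubs $B_\alpha\subseteq\alpha$, for limit $\alpha<\lambda$, such that
$B_\alpha=B_\beta\cap\alpha$ for all $\alpha\in\acc(B_\beta)$, but no club
$B\subseteq\lambda$ satisfies $B_\alpha=B\cap\alpha$ for all
$\alpha\in\acc(B)$.
\end{description}
Suppose that $\seq{B_\alpha}$ is such a sequence.

\begin{lem}
Let $M\prec H(\theta)$ be approachable and contain $\seq{B_\alpha}$, with
$\theta$ large, and let $\alpha=\sup(M\cap\lambda)$.
The set $\Sigma(M)$ of nonempty $y\subseteq M\cap\lambda$ with
$\sup(y)\in\alpha\setminus B_\alpha$ is open and $M$-stationary in
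$[\lambda]^{<\kappa}$.
\end{lem}

Assuming the lemma, apply $\MRP(h)$ to $\Sigma$.
Put $\alpha_\nu=\sup(N_\nu\cap\lambda)$ and $\beta=\sup_\nu\alpha_\nu$.
The set of $\nu$ with $\alpha_\nu\in B_\beta$ is a club in $\kappa$, so the
chain reflects $\Sigma$ at one of its limit points $\nu$.
But $B_{\alpha_\nu}=B_\beta\cap\alpha_\nu$ contains $\alpha_\xi$ for cofinally
many $\xi<\nu$.
This contradiction refutes $\square(\lambda)$.

\begin{proof}
Openness holds because $B_\alpha$ is closed in $\alpha$.
Let $E\in M$ be a club, let $T$ be the set of suprema of its nonempty elements,
and let $T'$ be the set of limit points of $T$ of cofinality $\omega$.
If $\Sigma(M)$ misses $E\cap M$, then $T\cap M\subseteq B_\alpha$, and so
$T'\cap M\subseteq\acc(B_\alpha)$.
Hence $B_\eta=B_{\eta'}\cap\eta$ for all $\eta<\eta'$ in $T'\cap M$.
By elementarity this holds throughout the unbounded set $T'$, and
$\bigcup_{\eta\in T'}B_\eta$ is a club of the forbidden kind.
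\end{proof}

Next suppose that $\mu>\kappa$ is the least cardinal of cofinality $\omega$
with $\mu^\omega>\mu^+$.
As $2^\kappa=\kappa^+$, we have $\rho^\omega<\mu$ for all $\rho<\mu$.
Let $\seq{\mu_n}$ be increasing infinite cardinals with supremum $\mu$.
Following Viale, write each $\beta<\mu^+$ as an increasing union of sets
$b_n$ of size at most $\mu_n$, and recursively let $K(n,\beta)$ be the closure,
in the order topology, of $b_n\cup\bigcup_{\gamma\in b_n}K(n,\gamma)$.
These sets have size at most $\mu_n$, increase with $n$, and cover $\beta$.
If $\gamma<\beta$, then $K(n,\gamma)\subseteq K(n,\beta)$ for all large $n$.

A model $M$ has at most $2^\kappa<\mu$ subsets.
We can therefore fix $\gamma_M<\mu^+$ such that every set $K(n,\beta)\cap M$ is
contained in some $K(m,\gamma_M)$.

\begin{lem}
Let $M\prec H(\theta)$ be approachable and contain $K$, with $\theta$ large.
Let $\Sigma(M)$ consist of the nonempty $y\subseteq M\cap\mu^+$ such that
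$y\cap\kappa$ is bounded in $\kappa_M$ and
$$\sup(y)\notin K(w(y\cap\kappa,\kappa_M),\gamma_M).$$
Then $\Sigma(M)$ is open and $M$-stationary in $[\mu^+]^{<\kappa}$.
\end{lem}

Again we first draw the conclusion.
Apply $\MRP(h)$, and put $\alpha_\nu=\sup(N_\nu\cap\mu^+)$ and
$\beta=\sup_\nu\alpha_\nu$.
Since $\beta$ has uncountable cofinality, some $K(n,\beta)$ is unbounded in
$\beta$, and hence contains $\alpha_\nu$ for a club of $\nu$.
Let $\nu$ be a limit point of this club at which the chain reflects $\Sigma$,
and let $M=N_\nu$.
Choose $m$ with $K(n,\beta)\cap M\subseteq K(m,\gamma_M)$.
Then $\alpha_\xi\in K(m,\gamma_M)$ for cofinally many $\xi<\nu$, while
$w(\kappa_{N_\xi},\kappa_M)\geq m$ for all large $\xi<\nu$.
This contradicts reflection at $\nu$, so there is no such $\mu$.

Under $\FA(h)$ we have $2^\omega=\kappa^+$, so this verifies $\SCH$ at every
singular cardinal of countable cofinality.
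By Silver's theorem \cite[Theorem 8.13]{Jech}, it then holds at all singular
cardinals.
We finish with the proof of the lemma.

\begin{proof}
For openness, first choose a finite subset of $y$ which fixes the value of $w$,
and then use that the corresponding set $K(n,\gamma_M)$ is closed.

Let $E\in M$ be a club.
There is a $\gamma<\kappa_M$ such that
$$A=\{\sup(y):\emptyset\neq y\in E\text{ and }y\cap\kappa\subseteq\gamma\}$$
is unbounded in $\mu^+$.
Only $\mu^+$ countable sets are contained in sets of the form $K(n,\beta)$,
while $A$ has more than $\mu^+$ countable subsets.
So some countable $a\subseteq A$ is contained in no $K(n,\beta)$, and we may
take $a\in M$.
Pick $\alpha\in a\setminus K(w(\gamma,\kappa_M),\gamma_M)$.
Since $\alpha\in M$, there is a $y\in E\cap M$ witnessing that $\alpha\in A$.
By the monotonicity of $w$ and $K$, this $y$ is in $\Sigma(M)$.
\end{proof}

\end{document}
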